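\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\dist}{dist}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{The weak Hedetniemi conjecture is false for circulant graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
We show that the tensor product of two circulant graphs can have bounded chromatic number while the chromatic numbers of both factors tend to infinity. That is, there is an absolute constant $c$ such that, for every $n$ and every sufficiently large $N$, the cyclic group $\Z_N$ has Cayley graphs $G$ and $H$ of chromatic number at least $n$ with $\chi(G\times H)\le c$.
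\end{abstract}

\section{Introduction}
The \emph{tensor product} $G\times H$ of two graphs has vertex set $V(G)\times V(H)$, with $(x,y)\sim(x',y')$ exactly when $x\sim x'$ and $y\sim y'$. A proper coloring of either factor lifts to the product, so
\begin{equation}\label{eq:conj}
\chi(G\times H)\le\min\{\chi(G),\chi(H)\}.
\end{equation}
Hedetniemi's conjecture~\cite{He} asserted that \eqref{eq:conj} is an equality. El-Zahar and Sauer~\cite{ElSa} confirmed this when the right-hand side is at most $4$, and Zhu~\cite{Zh11} established the corresponding identity for the fractional chromatic number $\chi_f$. The survey~\cite{Zh25} gives an account of the history.

Shitov~\cite{Sh} found the first counterexamples, and Tardif and Zhu~\cite{TaZh} showed that the two sides of \eqref{eq:conj} can differ by any amount. He and Wigderson~\cite{HeWi} separated them by a constant factor: for some $\delta\ge 10^{-9}$ and all large $c$, two graphs of chromatic number at least $(1+\delta)c$ can have a $c$-colorable product. Zhu~\cite{Zh20} raised the factor to $2-o(1)$, and Tardif~\cite{Ta} sharpened this further. In 2026, Raanes~\cite{Ra} announced graphs of arbitrarily large chromatic number with a $4$-colorable product. According to Zeiss~\cite{Ze}, the argument needs a correction, after which it gives a $5$-colorable product.

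Raanes's factors are finite subgraphs of Borsuk-type graphs on spheres. Here we show that an unbounded gap occurs even among \emph{circulant} graphs, the Cayley graphs of finite cyclic groups. We know of no published counterexample to Hedetniemi's conjecture in which both factors are circulant.

\begin{thm}\label{thm:main}
There is an absolute constant $c\le 10^{80}$ with the following property. For every $n$ and all sufficiently large $N$, there are circulant graphs $G,H$ on $N$ vertices with
\[
\chi(G)\ge n,\qquad \chi(H)\ge\chi_f(H)\ge n,\qquad \chi(G\times H)\le c.
\]
\end{thm}

Thus the theorem of He and Wigderson holds for every $\delta$, with a threshold on $c$ that does not depend on $\delta$, and with circulant factors of the same prime order. By Zhu's fractional identity, one cannot also require $\chi_f(G)$ to be large.

The \emph{Poljak--R\"odl function}~\cite{PoRo} $f(n)$ is the least value of $\chi(G\times H)$ subject to $\chi(G),\chi(H)\ge n$, and the weak Hedetniemi conjecture stated that $f$ is unbounded. Let $f_{\mathrm{circ}}(n)\ge f(n)$ be the same minimum taken over circulant graphs. Theorem~\ref{thm:main} and~\cite{ElSa} give
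\[
4\le f_{\mathrm{circ}}(n)\le 10^{80}\qquad\text{for all }n\ge4.
\]
Our constant is far larger than the one known for unrestricted graphs. We have not optimized it, and we were unable to decide whether four colors suffice for circulants.

There is a specific obstacle in the circulant case. The usual way to color an abelian Cayley graph is to find a homomorphism $\alpha$ to a torus $(\R/\Z)^d$ that keeps every generator away from $0$. But if $\chi(G),\chi(H)>r^d$, then cutting the torus into $r^d$ cubes yields generators $s$ of $G$ and $t$ of $H$ with $\alpha(s,0)$ and $\alpha(0,t)$ within $1/r$ of $0$ in each coordinate. The generator $(s,t)$ of $G\times H$ then lands within $2/r$ of $0$. So any proof of Theorem~\ref{thm:main} must color with boundedly many colors a Cayley graph that has no torus coloring of bounded complexity. In particular, the theorem is incompatible with a positive answer to the uniform version of Katznelson's question on Bohr recurrence~\cite{Ka,GlKoRi}.

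Our proof uses neither exponential graphs nor Raanes's equivariant map. The vertices of $G$ are long complex vectors, and an edge multiplies almost all coordinates by approximately the same root of unity $\omega$. The edges of $H$ come in $K=K(n)$ types, each of which forms a $3$-colorable graph. We build a random map $F$ from $V(G\times H)$ to $\C^k$ such that, at each vertex, the edges of all types beyond some level approximately multiply $F$ by $\omega$. Six colors suffice for these edges, however large $k$ is (Lemma~\ref{lem:six}). The level is high only near points where $F$ is small, and for large $k$ these points form small clusters. The main step (Lemma~\ref{lem:list}) is a bounded coloring near the clusters that deals with all but $60$ types at each vertex. The types left over are handled by their own $3$-colorings.

All logarithms are natural, and $[j]=\{1,\dots,j\}$.

\section{Definitions and Basic Results}
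For an abelian group $\Gamma$ and $S\subseteq\Gamma\setminus\{0\}$, the graph $\Cay(\Gamma,S)$ has vertex set $\Gamma$, with $u\sim v$ when $u-v\in S\cup(-S)$. For $\theta\in\R$, let $\langle\theta\rangle$ be the residue of $\lfloor 3\theta/2\rfloor$ modulo $3$. Then
\begin{equation}\label{eq:three}
\tfrac23\le|\theta-\theta'|\le\tfrac43\quad\Longrightarrow\quad\langle\theta\rangle\ne\langle\theta'\rangle.
\end{equation}

Let $q$ be an odd prime, let $\omega=e^{2\pi i/q}$, and let $0<\eps<|1-\omega|$. The graph $B_q(d,\eps)$ has the Euclidean unit sphere of $\C^d$ as its vertex set, with $u\sim v$ when $|v-\omega u|\le\eps$ or $|u-\omega v|\le\eps$. These are generalized Borsuk graphs of the kind used in~\cite{Ra}. Their chromatic number is known to grow with $d$; we include the short argument, in the form found in~\cite{TsTsYo}. It uses Dold's theorem~\cite{Do}: if $\Z_q$ acts freely on spheres $S^a$ and $S^b$ and there is a continuous equivariant map $S^a\to S^b$, then $a\le b$.

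\begin{lem}\label{lem:dold}
For every $n$ and $\eps$, we have $\chi(B_q(nq,\eps))>n$.
\end{lem}
\begin{proof}
Suppose that $A_1,\dots,A_n$ are nonempty independent sets covering the sphere, and let $D(v)\in\R^n$ list the Euclidean distances from $v$ to these sets. If $v\in A_i$, then $\omega v$ is at distance at least $\eps$ from $A_i$. Hence $D(\omega v)\neq D(v)$ for all $v$. Subtract from each entry of the tuple $(D(\omega^lv))_{l\in\Z_q}$ the mean of the entries, and normalize. This is a continuous equivariant map from $S^{2nq-1}$ to the unit sphere in the space of zero-sum tuples in $(\R^n)^q$. The latter sphere has dimension $n(q-1)-1$, and the cyclic shift acts freely on it because $q$ is prime. This contradicts Dold's theorem.
\end{proof}

When the dimension is small compared with $q$, the chromatic number is bounded by an absolute constant. The counting function in the next proof is the one from Lindenstrauss's topological Rokhlin lemma~\cite[Lemma 3.3]{Li}.

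\begin{lem}\label{lem:six}
If $q>2k$, then $\chi(B_q(k,\eps))\le6$ for some $\eps>0$.
\end{lem}
\begin{proof}
Let $\psi(v)=\operatorname{Re}(v_1+v_2^2+\dots+v_k^k)$. The frequencies $\pm1,\dots,\pm k$ are distinct and nonzero modulo $q$. So for each unit vector $v$, the function $l\mapsto\psi(\omega^lv)$ on $\Z_q$ has mean zero and does not vanish identically. By compactness, there is an $\eta>0$ such that every orbit contains a point with $\psi\ge\eta$ and a point with $\psi\le-\eta$.

Take a continuous function $w$ from the sphere to $[0,1]$ that equals $1$ where $\psi\ge0$ and $0$ where $\psi\le-\eta$, and set
\[
\theta(v)=\sum_{a\ge0}\ \prod_{l=0}^{a}w(\omega^{-l}v).
\]
The terms with $a\ge q-1$ vanish, so $\theta$ is continuous. Moreover, $\theta(\omega u)=w(\omega u)(1+\theta(u))$. If $\psi(v)\ge0$ and $|v-\omega u|\le\eps$, then $w(v)=1$, and for small enough $\eps$ uniform continuity gives $|\theta(v)-\theta(u)-1|\le\frac13$. By \eqref{eq:three}, $\langle\theta\rangle$ properly colors $\{\psi\ge0\}$. The same argument applied to $-\psi$ colors the rest of the sphere with three new colors.
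\end{proof}

The next lemma lets us ignore the orders of our cyclic groups.

\begin{lem}\label{lem:order}
Let $G_0,H_0$ be circulant graphs, each on fewer than $N/2$ vertices. Then there are circulant graphs $G\supseteq G_0$ and $H\supseteq H_0$ on $N$ vertices with $\chi(G\times H)\le4\chi(G_0\times H_0)$.
\end{lem}
\begin{proof}
Write $G_0=\Cay(\Z_A,S)$. Let $S'$ consist of the integers in $[A-1]$ whose residues lie in $S\cup(-S)$, and let $G=\Cay(\Z_N,S')$. The vertices $0,\dots,A-1$ span a copy of $G_0$. Split $\{0,\dots,N-1\}$ into the integers below $N/2$ and the rest. Adjacent vertices in the same half differ by an element of $\pm S'$ as integers, so their residues modulo $A$ are adjacent in $G_0$. Define $H$ likewise. Now color a vertex of $G\times H$ by the halves containing its two coordinates, together with the color of its reduction in $G_0\times H_0$.
\end{proof}

Finally, we need an anticoncentration estimate for the map $\phi(z)=z/(1+|z|)$ from $\C$ to the unit disk. Note that $\phi$ is $1$-Lipschitz and commutes with rotations. Recall Erd\H os's Littlewood--Offord inequality~\cite{Er}: if $a_1,\dots,a_L$ are real numbers of absolute value at least $\frac12$, then the sum $\sum\pm a_i$ with independent uniform signs lies in any given interval of length $\Delta$ with probability $O((\Delta+1)/\sqrt L)$.

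\begin{lem}\label{lem:LO}
Let $x_1,\dots,x_M\in\C$ have modulus $1$, and let $\zeta=M^{-1/2}\sum\pm x_i$, with independent uniform signs. If $v\in\C$ and $1/M\le\delta\le1$, then $\Pr[|\phi(\zeta)-v|\le\delta]=O(\sqrt\delta)$.
\end{lem}
\begin{proof}
Put $r=\delta^{-1/4}$. Since $\E|\zeta|^2=1$, we have $\Pr[|\zeta|>r]\le\sqrt\delta$. The inverse of $\phi$ is $(1+r)^2$-Lipschitz on the disk of radius $r/(1+r)$, so the set $\{z:|z|\le r,\ |\phi(z)-v|\le\delta\}$ has diameter at most $2\delta(1+r)^2\le8\sqrt\delta$. Either at least half of the $x_i$ satisfy $|\operatorname{Re}x_i|\ge\frac12$, or at least half satisfy $|\operatorname{Im}x_i|\ge\frac12$. Conditioning on the other signs and applying Erd\H os's inequality, we see that $\zeta$ lies in this set with probability $O(\sqrt\delta+M^{-1/2})=O(\sqrt\delta)$.
\end{proof}

\section{Approximate Heights}\label{sec:heights}
Throughout this section, $K$ is fixed, $R=2K+1$, and $M$ is a large integer. Each $o(1)$ tends to $0$ as $M\to\infty$, at a rate depending only on $K$.

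A subset $T$ of an abelian group is \emph{$L$-independent} if the only integer relation $\sum_{t\in T}a_tt=0$ with $\sum|a_t|\le L$ is the trivial one. Let $\Gamma$ be a finite abelian group, and let $T\subseteq\Gamma$ be $2RM$-independent and partitioned into sets $T_1,\dots,T_j$, where $j\le K$. Distances in $\Gamma$ are measured in $\Cay(\Gamma,T)$. A \emph{chain} is a sequence in $\Gamma$ whose consecutive terms are at distance at most $R$. A \emph{cluster} is a set in which any two points are joined by a chain inside the set.

An element $z$ with $\dist(0,z)\le RM$ has a unique expression $z=\sum a_tt$ with $\sum|a_t|\le RM$. For $i\in[j]$, define its $i$th \emph{height} and \emph{length} by
\[
h_i(z)=\sum_{t\in T_i}a_t,\qquad d_i(z)=\sum_{t\in T_i}|a_t|.
\]
Then $|h_i(z)|\le d_i(z)$ and $\sum_id_i(z)=\dist(0,z)$. If $\dist(0,z)<RM$ and $t\in T$, then
\begin{equation}\label{eq:step}
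h_i(z+t)=h_i(z)+\mathbf 1_{t\in T_i},\qquad |d_i(z+t)-d_i(z)|\le1.
\end{equation}

\begin{Def}
Let $G$ be a graph. A function $\rho:V(G)\times\Gamma\to[0,\infty)$ is \emph{scattered} if
\begin{enumerate}
\item[(i)] $|\rho(x,z)-\rho(x',z)|\le M^{-1/4}$ whenever $x\sim x'$ and $z\in\Gamma$, and
\item[(ii)] for each $x$, every cluster in $\{z:\rho(x,z)\le4\}$ has fewer than $M$ points.
\end{enumerate}
We write $\Omega(\rho)$ for the set of pairs $(x,u)$ such that $\rho(x,z)\le3$ for some $z$ with $\dist(u,z)\le K$. For $t\in T$, a \emph{$t$-step} is a pair $P=(x,u)$, $P'=(x',u+t)$ of elements of $\Omega(\rho)$ with $x\sim x'$.
\end{Def}

For a fixed $x$, we could color the vicinity of a cluster by the parity of the total height above a base point. However, clusters merge and split as $x$ moves, and the base point would have to jump. We therefore average over nearby base points, which introduces an error in each height. The next lemma bounds the sum of these errors independently of $K$. Its proof averages over scales so that logarithms of volumes telescope, a device familiar from the theory of Lipschitz extension (see e.g.~\cite{LeNa}).

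\begin{lem}\label{lem:heights}
If $\rho$ is scattered, then there are functions $\theta_i:\Omega(\rho)\to\R$ and $\mu_i:\Omega(\rho)\to[0,\infty)$, for $i\in[j]$, such that $\sum_i\mu_i(P)\le5+o(1)$ for all $P$, and every $t$-step $P,P'$ satisfies
\[
|\theta_i(P')-\theta_i(P)-\mathbf 1_{t\in T_i}|\le3\mu_i(P)+o(1),\qquad |\mu_i(P')-\mu_i(P)|=o(1).
\]
\end{lem}
\begin{proof}
For each $P=(x,u)\in\Omega(\rho)$, fix a point $z_P$ with $\dist(u,z_P)\le K$ and $\rho(x,z_P)\le3$. Let $\beta_P(z)$ be the least $\beta\ge0$ such that some chain from $z_P$ to $z$ lies in $\{\rho(x,\cdot)\le3+\beta\}$, or $\infty$ if there is no such $\beta$. The set $C_P=\{z:\beta_P(z)\le1\}$ is a cluster containing $z_P$. By (ii), $|C_P|<M$, and so $\dist(u,z)<RM$ for all $z\in C_P$.

Put
\[
\ell=(\log M)^2,\qquad s_0=M^{-1/5},\qquad s_1=\frac1{\log M},\qquad \Lambda=\log\frac{s_1}{s_0}=\Big(\frac15-o(1)\Big)\log M.
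\]
For $s\in[s_0,s_1]$, give each $z\in C_P$ the weight $\exp(-\ell\beta_P(z)-s\dist(u,z))$. Let $Z_P(s)$ be the total weight, and let $\E_{P,s}$ denote expectation over a point $z\in C_P$ chosen with probability proportional to its weight. Since $\beta_P(z_P)=0$, we have $e^{-K}\le Z_P(s)\le M$. Define
\[
\theta_i(P)=\frac1\Lambda\int_{s_0}^{s_1}\E_{P,s}[h_i(u-z)]\,\frac{ds}s,\qquad
\mu_i(P)=\frac1\Lambda\int_{s_0}^{s_1}\E_{P,s}[d_i(u-z)]\,ds.
\]
The derivative of $\log Z_P(s)$ is $-\E_{P,s}[\dist(u,z)]$, so
\[
\sum_i\mu_i(P)=\frac{\log Z_P(s_0)-\log Z_P(s_1)}{\Lambda}\le\frac{\log M+K}\Lambda=5+o(1).
\]

Now let $P=(x,u)$, $P'=(x',u')$ be a $t$-step. Since $\dist(z_P,z_{P'})\le2K+1=R$, we may prepend $z_{P'}$ to any chain starting at $z_P$. By (i), this gives $\beta_{P'}\le\beta_P+M^{-1/4}$, and the same holds with $P$ and $P'$ exchanged. In particular, $C=C_P\cap C_{P'}$ is nonempty, and $\beta_P\ge\frac12$ on $C_P\setminus C$. The set $C_P\setminus C$ therefore has probability at most $Me^{K-\ell/2}$, which is smaller than any fixed power of $1/M$. All heights and lengths involved are at most $RM$ in absolute value. Thus conditioning on $z\in C$ changes each expectation above by $o(1)$, uniformly in $s$. The same is true for $P'$.

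Fix $s$, and let $\nu$ and $\nu'$ be the two conditioned distributions on $C$. The logarithms of the two weights of a point of $C$ differ by at most $s+\ell M^{-1/4}=(1+o(1))s$. After normalizing, we get $|\log(\nu'(z)/\nu(z))|\le(2+o(1))s$. Since $s=o(1)$, it follows that
\[
|\nu'(z)-\nu(z)|\le3s\,\nu(z)\qquad\text{for all }z\in C.
\]
Together with \eqref{eq:step}, this yields
\begin{align*}
\big|\E_{\nu'}[h_i(u'-z)]-\E_\nu[h_i(u-z)]-\mathbf 1_{t\in T_i}\big|&\le3s\,\E_\nu[d_i(u-z)],\\
\big|\E_{\nu'}[d_i(u'-z)]-\E_\nu[d_i(u-z)]\big|&\le1+3s\,\E_\nu[d_i(u-z)].
\end{align*}
Integrating the first inequality against the probability measure $ds/(\Lambda s)$ gives the claim about $\theta_i$. Integrating the second against $ds/\Lambda$ gives
\[
|\mu_i(P')-\mu_i(P)|\le s_1/\Lambda+3s_1\mu_i(P)+o(1)=o(1).\qedhere
\]
\end{proof}

We cannot afford to record all of the $\theta_i$. Instead, we split $[j]$ into boundedly many intervals of small total error and record one sum for each interval. The endpoints of the intervals are set aside in a list.

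\begin{lem}\label{lem:list}
Suppose that $\rho$ is scattered and $M$ is sufficiently large in terms of $K$. Then each $P\in\Omega(\rho)$ can be given one of $6^{60}$ colors $\kappa(P)$, and a list $(i_1(P),\dots,i_{60}(P))$ of positive integers, so that the following holds. If $P,P'$ is a $t$-step with $t\in T_i$ and $\kappa(P)=\kappa(P')$, then $P$ and $P'$ have the same list, and $i$ appears in it.
\end{lem}
\begin{proof}
Take $\theta_a,\mu_a$ from Lemma~\ref{lem:heights}, and set $\mu_a=0$ for $a>j$. Let $\Phi_P:[0,\infty)\to[0,\infty)$ be the continuous function with $\Phi_P(0)=0$ and slope $\mu_a(P)+\frac1{2K}$ on $[a-1,a]$, for each positive integer $a$. For $0\le l\le60$, put
\[
\xi_l(P)=\Phi_P^{-1}(l/10),\qquad i_l(P)=\lceil\xi_l(P)\rceil.
\]
Since $\Phi_P(j)<6$, we have $0=i_0(P)<i_1(P)\le\dots\le i_{60}(P)$ and $i_{60}(P)>j$. For $l\in[60]$, let
\[
I_l(P)=\{a\in[j]:i_{l-1}(P)<a<i_l(P)\},\qquad \Theta_l(P)=\sum_{a\in I_l(P)}\theta_a(P).
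\]
If $a\in I_l(P)$, then $[a-1,a]\subseteq[\xi_{l-1}(P),\xi_l(P)]$. Hence $\sum_{a\in I_l(P)}\mu_a(P)\le\frac1{10}$. The color $\kappa(P)$ records, for each $l\in[60]$, the parity of $i_l(P)$ and the residue $\langle\Theta_l(P)\rangle$.

Consider a $t$-step with $t\in T_i$ and $\kappa(P)=\kappa(P')$. By Lemma~\ref{lem:heights}, $\Phi_P$ and $\Phi_{P'}$ differ by $o(1)$ everywhere. Their slopes are at least $\frac1{2K}$, so $|\xi_l(P)-\xi_l(P')|<1$. The integers $i_l(P)$ and $i_l(P')$ thus differ by at most $1$ and have the same parity, so they are equal. If $i$ is not in this common list, then $i\in I_l(P)=I_l(P')$ for some $l$. Summing the bounds of Lemma~\ref{lem:heights} over this interval gives
\[
|\Theta_l(P')-\Theta_l(P)-1|\le\tfrac3{10}+o(1)\le\tfrac13.
\]
By \eqref{eq:three}, this contradicts $\kappa(P)=\kappa(P')$.
\end{proof}

\section{The Construction}
Fix $n\ge2$, and set
\[
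K=\binom{2n}2,\qquad R=2K+1,\qquad k=120R(K+1)^2.
\]
Choose a prime $q>2k$, and let $\omega=e^{2\pi i/q}$ and $m=2nq+8$. Fix an $\eps$ and a proper $6$-coloring of $B_q(k,\eps)$ as in Lemma~\ref{lem:six}. All of these depend only on $n$. From now on $M$ is sufficiently large in terms of $n$, and implicit constants may depend on $n$.

Our first factor is a variant of the graphs of K\v r\'i\v z~\cite{Kr}, with $q$th roots of unity in place of signs; see~\cite{LiWuYaZh} for related graphs. Choose distinct primes $r_1,\dots,r_M\in[M,M^2]$. Let $X$ be the multiplicative group of vectors $x\in\C^M$ with $x_i^{r_i}=1$ for every $i$. This group is cyclic, of order at most $M^{2M}$. Let $G_0$ be its Cayley graph in which $x\sim x'$ when
\[
\|x'-\omega x\|_1\le m\qquad\text{or}\qquad\|x-\omega x'\|_1\le m.
\]
There are no loops, since $M|1-\omega|>m$.

\begin{lem}\label{lem:G}
We have $\chi(G_0)>n$.
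\end{lem}
\begin{proof}
Let $d=nq$, and take linear forms $L_1,\dots,L_M$ on $\C^d$, any $d$ of which are linearly independent. By compactness, there is an $\eta>0$ such that each unit vector $v$ satisfies $|L_i(v)|\ge\eta$ for all but at most $d$ indices $i$. Define $x(v)\in X$ by letting $x(v)_i$ be an $r_i$th root of unity closest to $L_i(v)/|L_i(v)|$, or $1$ if $L_i(v)=0$. Each rounding error is at most $\pi/M$. So if $\eps'$ is small enough and $|v'-\omega v|\le\eps'$, then $|x(v')_i-\omega x(v)_i|\le8/M$ whenever $|L_i(v)|\ge\eta$. Hence $\|x(v')-\omega x(v)\|_1\le2d+8=m$. Thus $v\mapsto x(v)$ is a homomorphism from $B_q(d,\eps')$ to $G_0$, and Lemma~\ref{lem:dold} applies.
\end{proof}

For the second factor, choose distinct primes $Q_1,\dots,Q_K\in[M^{6RM},2M^{6RM}]$. Let
\[
Y_j=\Z_{Q_1}\times\dots\times\Z_{Q_j},\qquad Y=Y_K,\qquad W_j=\{y\in Y:y_1=\dots=y_{j-1}=0\},
\]
and write $\pi_j$ for projection onto the first $j$ coordinates. We pick generators at random, as in the theorem of Alon and Roichman~\cite{AlRo}.

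\begin{lem}\label{lem:T}
Let $\gamma=1/(2nK)$. For each $j\in[K]$, there is a set $T_j\subseteq W_j$ of size $M^2$ such that
\begin{enumerate}
\item[(a)] the $j$th coordinates of the elements of $T_j$ are distinct and form a $2RM$-independent subset of $\Z_{Q_j}$, and
\item[(b)] if $U,V\subseteq W_j$ both have density at least $\gamma$, then $U+T_j$ meets $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $M^2$ elements of $W_j$ independently and uniformly. There are at most $(2M^2+1)^{2RM}=o(Q_j)$ nonzero integer coefficient vectors of $\ell_1$-norm at most $2RM$. Each gives a relation among the $j$th coordinates with probability $1/Q_j$. So (a) holds with probability $1-o(1)$.

By Hoeffding's inequality, the average over the chosen elements of a given nontrivial character of $W_j$ exceeds $\gamma/2$ in modulus with probability $e^{-\Omega(M^2)}$. There are only $e^{O(M\log M)}$ characters, so with probability $1-o(1)$ this happens for none of them. In that case, let $U,V$ have densities $\alpha,\alpha'\ge\gamma$. Fourier expansion, Cauchy--Schwarz and Parseval give
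\[
\E_{t\in T_j}\E_{y\in W_j}[\mathbf 1_U(y)\mathbf 1_V(y+t)]\ge\alpha\alpha'-\tfrac\gamma2\sqrt{\alpha\alpha'}>0,
\]
which proves (b).
\end{proof}

Let $p_1,\dots,p_{2n}$ be the first $2n$ primes, and let $e_1,\dots,e_{2n}$ be the standard generators of $D=\Z_{p_1}\times\dots\times\Z_{p_{2n}}$. List the two-element subsets of $[2n]$ as $\{a_j,b_j\}$, $j\in[K]$, and define
\[
H_0=\Cay\big(D\times Y,\ \{(e_{a_j}-e_{b_j},t):j\in[K],\ t\in T_j\}\big).
\]
All the primes involved are distinct, so $H_0$ is circulant. An edge arising from $t\in T_j$ has \emph{type} $j$, as does any edge of $G_0\times H_0$ lying over it. An edge of type $j$ changes coordinate $a_j$ of $D$ by $\pm1$. Hence there is a map $\tau_j:D\to[3]$ that distinguishes the ends of every such edge. For integers $j\notin[K]$, let $\tau_j$ be constant.

\begin{lem}\label{lem:H}
We have $\chi_f(H_0)\ge n$.
\end{lem}
\begin{proof}
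It suffices to show that an independent set $I$ in the subgraph induced on the $2n|Y|$ vertices $(e_a,y)$ has size at most $2|Y|$. Let $I_a=\{y:(e_a,y)\in I\}$. Call $(e_a,y)\in I$ \emph{rich} if $I_a$ has density at least $\gamma$ in the coset $y+W_j$ for every $j$. At most $2nK\gamma|Y|=|Y|$ elements of $I$ are not rich. If $(e_{a_j},y)$ and $(e_{b_j},y)$ were both rich, then Lemma~\ref{lem:T}(b), applied to $U=(I_{b_j}-y)\cap W_j$ and $V=(I_{a_j}-y)\cap W_j$, would give an edge inside $I$. So each $y$ accounts for at most one rich element, and $|I|\le2|Y|$.
\end{proof}

The elements $\pi_j(t)$, for $t\in T_1\cup\dots\cup T_j$, are distinct and form a $2RM$-independent subset of $Y_j$. Indeed, given a nontrivial relation of length at most $2RM$, take the least $i$ for which it involves an element of $T_i$; its $i$th coordinate then contradicts Lemma~\ref{lem:T}(a). Thus Section~\ref{sec:heights} applies to $\Gamma=Y_j$ with the sets $\pi_j(T_1),\dots,\pi_j(T_j)$, and we measure distances in $Y_j$ accordingly. The map $\pi_j:Y\to Y_j$ does not increase distances.

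We now define the random map. Let $\lambda=M^{-1/(5K+5)}$, so that $\lambda=o(1)$ and $\lambda^{K+1}=M^{-1/5}$. For each $j\in[K]$ and $z\in Y_j$, let $A_{j,z}$ be a $k\times M$ matrix with entries $\pm1$, to be chosen below. For $x\in X$ and $z\in Y_j$, put
\[
F_j(x,z)=\sum_{i=1}^j\lambda^i\,\phi\big(M^{-1/2}A_{i,\pi_i(z)}\,x\big)\in\C^k,
\]
where $\phi$ is applied to each coordinate. Write $F=F_K$, and let $\|\cdot\|$ be the maximum norm on $\C^k$. Whatever the matrices are, $\|F\|\le2\lambda$ and
\begin{equation}\label{eq:tail}
\|F(x,y)-F_j(x,\pi_j(y))\|\le2\lambda^{j+1}\qquad\text{for all }y\in Y.
\end{equation}
Also, since $\phi$ is $1$-Lipschitz and commutes with rotations, $\|x'-\omega x\|_1\le m$ implies
\begin{equation}\label{eq:rotate}
\|F_j(x',z)-\omega F_j(x,z)\|\le mM^{-1/2}\le M^{-1/4}\lambda^{K+1}.
\end{equation}

\begin{lem}\label{lem:scattered}
The matrices can be chosen so that, for every $j\in[K]$, the function $\rho_j(x,z)=\lambda^{-j-1}\|F_j(x,z)\|$ on $V(G_0)\times Y_j$ is scattered.
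\end{lem}
\begin{proof}
Condition (i) follows from \eqref{eq:rotate}. For (ii), choose all entries independently and uniformly. Fix $j$, a vertex $x$, and a cluster $C\subseteq Y_j$ of size $M$, and condition on the matrices with first index less than $j$. The event $\rho_j(x,z)\le4$ then says that each of the $k$ coordinates of $\phi(M^{-1/2}A_{j,z}x)$ lies within $4\lambda$ of a prescribed value. By Lemma~\ref{lem:LO}, each coordinate does so with probability $O(\sqrt\lambda)\le\lambda^{1/3}$. The rows of the matrices $A_{j,z}$, $z\in C$, are independent, so
\[
\Pr[\rho_j(x,z)\le4\text{ for all }z\in C]\le\lambda^{kM/3}=M^{-8R(K+1)M}.
\]

A ball of radius $R$ in $Y_j$ has at most $(2KM^2+1)^R\le M^{3R}$ points. By walking around a spanning tree, we can write any cluster of size $M$ as the set of terms of a chain with $2M$ steps. The number of triples $(j,x,C)$ is therefore at most
\[
K\,|X|\,|Y|\,M^{6RM}\le K2^KM^{(2+6RK+6R)M}\le M^{7R(K+1)M}.
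\]
By the union bound, for some choice of the matrices none of the sets $\{\rho_j(x,\cdot)\le4\}$ contains a cluster of size $M$. Every larger cluster contains one of size $M$, so (ii) holds.
\end{proof}

With these matrices fixed, we can color the product.

\begin{lem}\label{lem:main}
We have $\chi(G_0\times H_0)\le162\cdot18^{60}$.
\end{lem}
\begin{proof}
For $x\in X$ and $y\in Y$, define the real numbers $a(x,y)$ and $b(x,y)$ by
\[
\lambda^{a(x,y)}=\max\{\|F(x,y)\|,\lambda^{K+1}\},\qquad b(x,y)=\max_{z\in Y}\big(a(x,z)-\dist(y,z)\big).
\]
Then $0\le a\le b\le K+1$. The \emph{level} of a vertex $(x,(w,y))$ of $G_0\times H_0$ is $\lfloor b(x,y)\rfloor-1$. By \eqref{eq:rotate}, replacing $x$ by a neighbor changes $a$, and hence $b$, by $o(1)$. So $b$ changes by at most $1+o(1)$ along an edge of the product, and adjacent vertices have levels differing by at most $2$.

Suppose that $(x,(w,y))$ has level $j\ge1$. Then some $z\in Y$ satisfies $a(x,z)\ge j+1+\dist(y,z)$. This forces $\dist(y,z)\le K$ and $\|F(x,z)\|\le\lambda^{j+1}$, so $\rho_j(x,\pi_j(z))\le3$ by \eqref{eq:tail}. Hence $P=(x,\pi_j(y))$ lies in $\Omega(\rho_j)$, and Lemma~\ref{lem:list}, applied to $\rho_j$, gives it a color and a list.

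We color a vertex $(x,(w,y))$ of level $j$ with the following data, using a fixed default value for any item that is undefined:
\begin{enumerate}
\item[(1)] the residue of $j$ modulo $3$;
\item[(2)] if $j\ge1$, the color $\kappa(P)$ and the values $\tau_{i_1(P)}(w),\dots,\tau_{i_{60}(P)}(w)$;
\item[(3)] the values $\tau_{j+1}(w)$ and $\tau_{j+2}(w)$;
\item[(4)] if $F(x,y)\ne0$, the color of $F(x,y)/|F(x,y)|$ in $B_q(k,\eps)$.
\end{enumerate}
This uses at most $3\cdot(6^{60}\cdot3^{60})\cdot9\cdot6=162\cdot18^{60}$ colors.

Suppose that an edge of type $i$ joins two vertices $(x,(w,y))$ and $(x',(w',y'))$ of the same color. By (1), they have the same level $j$.

If $i\le j$, then the corresponding points $P,P'\in\Omega(\rho_j)$ form, in some order, a $t$-step with $t\in\pi_j(T_i)$. By Lemma~\ref{lem:list}, they have the same list, and it contains $i$. Then (2) gives $\tau_i(w)=\tau_i(w')$, which is impossible for an edge of type $i$. If $i\in\{j+1,j+2\}$, then (3) gives the same contradiction.

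Finally, suppose that $i\ge j+3$, and name the two vertices so that $\|x'-\omega x\|_1\le m$. We have $a(x,y)\le b(x,y)<j+2\le i-1$, and so $\|F(x,y)\|>\lambda^{i-1}$. Since $\pi_{i-1}(y)=\pi_{i-1}(y')$, the estimates \eqref{eq:tail} and \eqref{eq:rotate} give
\[
\|F(x',y')-\omega F(x,y)\|\le4\lambda^i+\lambda^{K+1}\le5\lambda\|F(x,y)\|.
\]
Thus both values of $F$ are nonzero, and their Euclidean normalizations $v,v'$ satisfy $|v'-\omega v|=O(\lambda)\le\eps$. They are adjacent in $B_q(k,\eps)$, contradicting (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
We may assume that $n\ge2$. The graphs $G_0$ and $H_0$ are circulant, and Lemmas~\ref{lem:G} and~\ref{lem:H} give $\chi(G_0)>n$ and $\chi_f(H_0)\ge n$. For every $N$ greater than twice both of their orders, Lemma~\ref{lem:order} provides circulant graphs $G\supseteq G_0$ and $H\supseteq H_0$ on $N$ vertices. These inherit the two lower bounds, and by Lemma~\ref{lem:main},
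\[
\chi(G\times H)\le4\cdot162\cdot18^{60}<10^{80}.\qedhere
\]
\end{proof}

\end{document}
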